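\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{example}[prop]{Example}

\newcommand\CC{\mathbb{C}}\newcommand\RR{\mathbb{R}}
\newcommand\QQ{\mathbb{Q}}\newcommand\ZZ{\mathbb{Z}}
\newcommand\NN{\mathbb{N}}\newcommand\PP{\mathbb{P}}
\newcommand\AAA{\mathbb{A}}\newcommand\GG{\mathbb{G}}
\newcommand\Li{\mathcal{L}}
\newcommand\Lrc{\mathcal{L}^{\mathrm{rc}}}
\newcommand\T{\mathbf{T}}
\newcommand\ord{\operatorname{ord}}
\newcommand\Res{\operatorname{Res}}
\newcommand\Bir{\operatorname{Bir}}
\newcommand\Val{\operatorname{Val}}

\title{Cancellation and unique factorization\\ for logarithmic volume forms}
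\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the birational cancellation problem for rationally connected complex
varieties equipped with a logarithmic volume form. Up to volume preserving
birational maps, each such variety is a product of indecomposable ones in
exactly one way. In particular, cancellation holds in every dimension for
rationally connected log Calabi--Yau pairs of index one. It fails in index two,
for forms with double poles, and without rational connectedness. We also prove
that, in the group of birational maps preserving a logarithmic volume form up to
a scalar, algebraic tori of the same dimension are conjugate.
\end{abstract}

\tableofcontents

\section{Introduction}

Zariski's birational cancellation problem asks whether two varieties are
birational when they become so after multiplication by a projective space.
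Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{BCSS} gave a
negative answer: there is an irrational complex threefold $X$ such that
$X\times\PP^3$ is rational. Thus the birational classes of rationally connected
varieties satisfy neither cancellation nor unique factorization.

\bigskip

A \textit{logarithmic volume form} is a nonzero rational form of top degree
whose poles are simple on every smooth birational model. The main examples come
from \textit{log Calabi--Yau pairs of index one}, that is, projective log
canonical pairs $(X,B)$ with $B$ reduced and $K_X+B\sim0$. Such a pair carries a
form with divisor $-B$, and a birational map between two pairs is crepant exactly
when it preserves these forms up to a scalar. Maps of this kind govern the
geometry of cluster varieties \cite{GHK,Cor} and have their own Sarkisov program
\cite{CK}.

\bigskip

This paper solves the cancellation problem in the presence of a volume form. Let
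$\Li$ be the set of classes $[X,\omega]$ of complex varieties with a logarithmic
volume form, up to birational maps preserving the form up to a scalar. The
cartesian product makes $\Li$ a commutative monoid, whose unit is the class of a
point. Let $\Lrc$ be the submonoid of rationally connected classes. A class of
positive dimension is \textit{indecomposable} if it is not a product of two
classes of positive dimension.

\begin{theo}\label{thm:main}
Every element of $\Lrc$ is a product of indecomposable elements, and the factors
are unique up to order. In particular, if $A,A',C\in\Lrc$ and $AC=A'C$, then
$A=A'$.
\end{theo}

The forms in Theorem \ref{thm:main} may have zeros, and their polar divisors
need not have a zero-dimensional stratum. The simplest indecomposable class is
$\T:=[\GG_m,du/u]$. It can be cancelled without any hypothesis on the other
factors.

\begin{theo}\label{thm:torus}
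Every $A\in\Li$ has a unique expression $A=A_0\T^a$ with $a\in\NN$ and $A_0$ not
divisible by $\T$. In particular, $A\T=A'\T$ implies $A=A'$.
\end{theo}

We give two applications.

\bigskip

\textbf{1. Log Calabi--Yau pairs.}
An $n$-dimensional pair has a \textit{toric model} if it is crepant birational to
$\PP^n$ with its coordinate hyperplanes, that is, if its class is $\T^n$. This is
the analogue of rationality for pairs; see \cite{Duc,Kal} for examples with and
without a toric model.

\begin{theo}\label{thm:pairs}
Let $(X,B)$, $(X',B')$ and $(Y,C)$ be rationally connected log Calabi--Yau pairs
of index one.
\begin{enumerate}
\item If $(X,B)\times(Y,C)$ and $(X',B')\times(Y,C)$ are crepant birational,
then so are $(X,B)$ and $(X',B')$.
\item The product $(X,B)\times(Y,C)$ has a toric model if and only if both
factors do.
\end{enumerate}
\end{theo}

\textbf{2. Tori of birational transformations.}
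The failure of ordinary cancellation produces non-conjugate maximal tori in the
Cremona groups of large rank \cite{Pop}. Let $\Bir(X,\omega)$ be the group of
birational self-maps of $X$ that multiply $\omega$ by a constant.

\begin{theo}\label{thm:conj}
Let $\omega$ be a logarithmic volume form on a variety $X$. Any two algebraic
tori of the same dimension in $\Bir(X,\omega)$ are conjugate in this group. All
maximal tori have the same dimension, so they too are conjugate.
\end{theo}

\textbf{Earlier work and scope.}
Logarithmic forms were used for biregular cancellation by Iitaka and Fujita
\cite{IF}. The birational classes of logarithmic volume forms, with their
products and residues, were studied by Chambert-Loir, Kontsevich and Tschinkel
\cite{CKT}, who organized them into a Burnside ring. Unlike them, we exclude the
zero form and ignore scalars. With these conventions, Theorem \ref{thm:main} says
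that the ring $\ZZ[\Lrc]$ is a polynomial ring.

We use the well known description of log canonical places as monomial valuations
\cite{JM,Kol13}. The idea of viewing them as a topological space attached to the
form comes from the skeleton of Kontsevich and Soibelman, developed in \cite{MN};
skeleta of products are studied in \cite{BM}. Theorem \ref{thm:torus} and the
second part of Theorem \ref{thm:pairs} follow quickly from this description, and
the latter may be known to specialists. The main result is Theorem
\ref{thm:main}. We know of no earlier cancellation or uniqueness theorem for
general factors in this setting. It cannot be deduced by passing to minimal log
canonical centers, because these do not satisfy cancellation (Example
\ref{ex:cubics}).

\subsection{Structure of the paper}

Section \ref{sec:prelim} describes the iterated residues of a product. In Section
\ref{sec:fact} we prove Theorems \ref{thm:torus} and \ref{thm:main}, and show by
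examples that the hypotheses are needed. Sections \ref{sec:pairs} and
\ref{sec:tori} contain the two applications.

\section{Preliminaries}\label{sec:prelim}

\textbf{General notation.}
Varieties are irreducible and defined over $\CC$. A variety is called
\textit{rationally connected} if a smooth projective model of it is. A product is
rationally connected if and only if its factors are. A \textit{divisor over} $X$
is a prime divisor $E$ on a smooth variety birational to $X$; we identify it with
its valuation $\ord_E$. The set $\NN$ contains $0$.

\subsection{Logarithmic volume forms}

\begin{definition}
A nonzero rational form $\omega$ of top degree on $X$ is a \textit{logarithmic
volume form} if $\ord_E(\omega)\geq-1$ for every divisor $E$ over $X$. We call $E$
\textit{polar} if equality holds.
\end{definition}

An \textit{snc model} of $\omega$ is a smooth projective model $X$ with a simple
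normal crossing divisor $D$ such that $\omega\in H^0(X,\Omega_X^n(\log D))$, where
$n=\dim X$. A logarithmic volume form has an snc model, by resolution of
singularities. Conversely, a nonzero form with an snc model is logarithmic, by
formula \eqref{eq:local} below. A product of snc models is an snc model of the
exterior product of the forms. This defines the multiplication of $\Li$.

Fix an snc model $(X,D)$. A \textit{stratum} of codimension $r\geq0$ is an
irreducible component $W$ of an intersection of $r$ distinct components of $D$.
The iterated Poincar\'e residue $\Res_W\omega$ is defined up to sign, and has
logarithmic poles along the divisor cut on $W$ by the other components of $D$. We
call $W$ \textit{polar} if $\Res_W\omega\neq0$, and in that case we write
$$
[W]:=[W,\Res_W\omega]\in\Li .
$$
A stratum containing a polar stratum is polar. The polar strata of a product of
snc models are the products of polar strata, and $[W\times W']=[W][W']$.

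\subsection{Monomial valuations}

Let $W$ be a stratum of codimension $r$, and let $x_1,\dots,x_r$ be equations of
the components of $D$ at its generic point. An element $f$ of the local ring at
that point has a formal expansion $f=\sum_m c_mx^m$ in which each $c_m$ is a unit
or zero. For $\alpha\in\RR_{\geq0}^r$, the formula
$$
v_{W,\alpha}(f):=\min\{\langle\alpha,m\rangle\,:\,c_m\neq0\}
$$
defines a real valuation of $\CC(X)$. For fixed $f\neq0$, its value is continuous
in $\alpha$. If some coordinates of $\alpha$ vanish, we obtain the valuation
attached to the remaining coordinates and the corresponding larger stratum. See
\cite[Section 3]{JM} for these facts. The next lemma is standard. We include a
proof because our forms may have zeros.

\begin{lemma}\label{lem:polar}
Let $(X,D)$ be an snc model of $\omega$. The positive rational multiples of the
valuations $\ord_E$, for $E$ a polar divisor over $X$, are exactly the valuations
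$v_{W,\alpha}$ with $W$ a polar stratum of codimension $r\geq1$ and
$\alpha\in\QQ_{>0}^r$. If $E$ corresponds to $(W,\alpha)$, then $\Res_E\omega$ is
logarithmic and
\begin{equation}\label{eq:residue}
[E]:=[E,\Res_E\omega]=[W]\,\T^{r-1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $E$ be any divisor over $X$, let $v:=\ord_E$, and let $C\subseteq X$ be its
center. At a general point $p$ of $C$, choose \'etale coordinates
$x_1,\dots,x_n$ such that $D=\{x_1\cdots x_r=0\}$, the first $r$ coordinates
vanish on $C$, and the others do not vanish at $p$. Then
\begin{equation}\label{eq:local}
\omega=h\,\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n},
\qquad h\in\mathcal O_{X,p}.
\end{equation}
A wedge product of logarithmic differentials has at most a simple pole along $E$.
It has no pole if all the functions involved have valuation zero.

Assume that $E$ is polar. Then $r\geq1$ and $v(h)=0$. Set $\alpha_i:=v(x_i)$ for
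$i\leq r$. Choose a basis $y,u_1,\dots,u_{r-1}$ of the group of Laurent monomials
in $x_1,\dots,x_r$ with $v(y)>0$ and $v(u_k)=0$ for all $k$. Denoting reduction to
$\CC(E)$ by a bar, we get
\begin{equation}\label{eq:resE}
\Res_E\omega=\pm\,v(y)\,\bar h\;
\bigwedge_{k=1}^{r-1}\frac{d\bar u_k}{\bar u_k}\wedge
\bigwedge_{j=r+1}^{n}\frac{d\bar x_j}{\bar x_j}.
\end{equation}
This form is nonzero, so the $\bar u_k$ and the $\bar x_j$ are algebraically
independent. The $\bar x_j$ belong to $\CC(C)$. Hence $C$ has dimension $n-r$ and
is a stratum $W$. It is polar because $\bar h\neq0$. Moreover, the $\bar u_k$ are
algebraically independent over $\CC(W)$.

In the expansion of a nonzero $f\in\mathcal O_{X,W}$, take the sum of the terms of
least $\alpha$-weight, and divide it by one of the monomials of that weight. The
result reduces to a nonzero Laurent polynomial in the $\bar u_k$ over $\CC(W)$.
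It follows that $v=v_{W,\alpha}$ and that
$\CC(E)=\CC(W)(\bar u_1,\dots,\bar u_{r-1})$. Thus \eqref{eq:resE} gives
\eqref{eq:residue}.

Conversely, let $W$ be polar and let $\alpha\in\QQ_{>0}^r$. Then $v_{W,\alpha}$ is
a rational multiple of the valuation of a divisor $E$ on a weighted blow-up along
$W$, with function field $\CC(W)(\bar u_1,\dots,\bar u_{r-1})$. The right hand
side of \eqref{eq:resE} is nonzero, so $E$ is polar.
\end{proof}

\subsection{Faces}

\begin{definition}
A \textit{face} of $A\in\Li$ is a class obtained from $A$ by a finite, possibly
empty, sequence of operations $[X,\omega]\mapsto[E,\Res_E\omega]$, where $E$ is a
polar divisor over $X$. It is \textit{proper} if the sequence is not empty.
\end{definition}

The set of faces depends only on the class $A$. Proper faces have dimension less
than $\dim A$. The faces of $\T$ are $\T$ and $1$. A smooth projective rationally
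connected variety of positive dimension has no nonzero regular form of top
degree. Hence \textit{every element of $\Lrc$ of positive dimension has a proper
face}. This face need not be rationally connected.

\begin{prop}\label{prop:faces}
Let $A_1,\dots,A_s\in\Li$.
\begin{enumerate}
\item If $F_i$ is a face of $A_i$ for each $i$, then $F_1\cdots F_s$ is a face of
$A_1\cdots A_s$.
\item Every face of $A_1\cdots A_s$ has the form $F_1\cdots F_s\T^j$, where $F_i$
is a face of $A_i$ and $j\in\NN$.
\end{enumerate}
\end{prop}

\begin{proof}
For the first statement, take residues in one factor at a time. For the second,
apply Lemma \ref{lem:polar} to a product of snc models. One residue operation
gives a class $[W_1]\cdots[W_s]\T^j$, where $[W_i]$ is a face of $A_i$. This class
is again a product, so we can repeat the argument, counting the copies of $\T$
among the factors.
\end{proof}

\subsection{Rationally connected fibrations}

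We use the following results of Campana, of Koll\'ar, Miyaoka and Mori (see
\cite[IV.5]{Kol96}), and of Graber, Harris and Starr \cite{GHS}. Every variety has
a smooth projective model $X$ with a surjective morphism $X\to R$ whose general
fibers are rationally connected and whose base is not uniruled. This fibration,
called the \textit{MRC fibration}, is unique up to birational equivalence. In
particular, the MRC fibration of a product is the product of the MRC fibrations.

Let $A=[X,\omega]\in\Li$. We may assume that the MRC fibration is a morphism on an
snc model $(X,D)$. Choose a nonzero rational form $\eta$ of top degree on $R$. For
general $b\in R$, the relative form $\omega/\eta$ restricts to a nonzero form on
the fiber $X_b$. By generic smoothness, $(X_b,D\cap X_b)$ is an snc model of this
form. We denote its class by
$$
A_b\in\Lrc .
$$
Changing $\eta$ multiplies the form on $X_b$ by a scalar. A birational map
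preserving $\omega$ up to a scalar induces a birational map of the bases, and
identifies the classes of corresponding general fibers. Finally, we have
\begin{equation}\label{eq:fibers}
(AA')_{(b,b')}=A_bA'_{b'}
\end{equation}
for general $b$ and $b'$. If $A\in\Lrc$, then $R$ is a point and $A_b=A$.

\section{Factorization of volume forms}\label{sec:fact}

\subsection{Cancelling a torus}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Existence follows by induction on the dimension. Assume that
$A_0\T^a=A_0'\T^{a'}$, where neither $A_0$ nor $A_0'$ is divisible by $\T$. By
Proposition \ref{prop:faces}, the class $A_0$ is a face of the left hand side.
Applying the same proposition to the right hand side, we get $A_0=F\T^j$ for a
face $F$ of $A_0'$. Since $A_0$ is not divisible by $\T$, we have $j=0$. Thus
$A_0$ is a face of $A_0'$, and by symmetry $A_0'$ is a face of $A_0$. Proper faces
have smaller dimension, so $A_0=A_0'$ and $a=a'$.
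\end{proof}

\subsection{Additive functions}

\textbf{General notation.}
We write $\Li_{<n}$ and $\Lrc_{<n}$ for the sets of classes of dimension less than
$n$. A function $w$ on one of these sets is \textit{additive} if
$w(AA')=w(A)+w(A')$ whenever $\dim A+\dim A'<n$.

\bigskip

We shall count indecomposable factors in the faces of a class. Since faces need
not belong to $\Lrc$, we first extend such counts to all classes.

\begin{lemma}\label{lem:extend}
A bounded additive function $w:\Lrc_{<n}\to\NN$ extends to an additive function
$\overline w:\Li_{<n}\to\NN$ with the following property: for every $A\in\Li_{<n}$,
there exists $F\in\Lrc$ with $\dim F\leq\dim A$ and $\overline w(A)=w(F)$.
\end{lemma}

\begin{proof}
Let $R$ be the base of the MRC fibration of $A$. The function $b\mapsto w(A_b)$ is
defined on a dense open subset of $R$ and takes finitely many values. Let $S(A)$
be the set of values that it takes on a Zariski dense subset. This set is not
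empty, because $R$ is irreducible, and it depends only on the class $A$. Define
$$
\overline w(A):=\max S(A).
$$
Only additivity needs a proof. By \eqref{eq:fibers}, on a dense open subset of
$R\times R'$, a level set for $AA'$ is a finite union of products of level sets
for $A$ and $A'$. Such a union is dense if and only if one of the products is. A
product of subsets is dense if and only if both subsets are. Hence
$S(AA')=S(A)+S(A')$, and the lemma follows.
\end{proof}

For $w$ as above and $V\in\Lrc$ of dimension $n\geq1$, we set
$$
M_w(V):=\max\{\overline w(F)\,:\,F\text{ is a proper face of }V\}.
$$
This number is intrinsic, but it can be computed from any factorization.

\begin{lemma}\label{lem:max}
Let $V=X_1\cdots X_s$, with $0<\dim X_i<n$ for all $i$. If $w(\T)=0$, then
$$
M_w(V)=\max\ \sum_{i=1}^s\overline w(F_i),
$$
where $F_i$ ranges over the faces of $X_i$ and at least one $F_i$ is proper.
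\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:faces} and the additivity of $\overline w$. If a proper
face of $V$ is written as $F_1\cdots F_s\T^j$, then some $F_i$ is proper for
dimension reasons.
\end{proof}

\subsection{Uniqueness of the factors}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Factorizations exist by induction on the dimension. We prove their uniqueness by
induction as well. Let $V\in\Lrc$ have dimension $n$, and assume uniqueness in
$\Lrc_{<n}$. For each indecomposable $Y\in\Lrc_{<n}$, the multiplicity of $Y$ is
then a well defined bounded additive function
$$
\mu_Y:\Lrc_{<n}\longrightarrow\NN .
$$

We may assume that $V$ is decomposable. Consider two factorizations of $V$ into
indecomposables. Each has at least two factors, and all factors have dimension
less than $n$. If every factor is $\T$, there is nothing to prove. Otherwise,
among the factors different from $\T$ that occur in either factorization, choose
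one, say $Z$, of maximal dimension $d$. Write the factorizations as
\begin{equation}\label{eq:two}
V=Z^m\,P\,\T^a=Z^{m'}\,P'\,\T^{a'},
\end{equation}
where $P$ and $P'$ are products of indecomposables different from $Z$ and $\T$. We
may assume that $m\geq m'$, so that $m\geq1$. There are three steps.

\bigskip

\noindent\underline{Step 1:} If $m>m'$, then \eqref{eq:two} reads $Z^m=Z^{m-1}Y$,
where $m\geq2$ and $Y$ is $\T$ or is decomposable.

\noindent\underline{Step 2:} Such an identity is impossible.

\noindent\underline{Step 3:} If $m=m'$, then the two factorizations agree.

\bigskip

\underline{Step 1.}
Let $Y\neq\T$ be an indecomposable class of dimension $d$. A proper face $F$ of
any factor in \eqref{eq:two} has dimension less than $d$, so that
$\overline\mu_Y(F)=0$. Recall that every factor has a proper face. Suppose that
$Y$ occurs $k$ times in one of the two factorizations. Lemma \ref{lem:max} gives
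\begin{equation}\label{eq:count}
M_{\mu_Y}(V)=
\begin{cases}
k-1&\text{if all factors of that factorization equal }Y,\\
k&\text{otherwise.}
\end{cases}
\end{equation}
Assume that $m>m'$. Formula \eqref{eq:count} yields
$m-1\leq M_{\mu_Z}(V)\leq m'$. Hence $m'=m-1$, and the first factorization is
$Z^m$. In particular, $m\geq2$, and the class $Y:=P'\T^{a'}$ has dimension $d$.

Suppose that $Y$ is indecomposable and different from $\T$. Then $Y=P'\neq Z$.
By \eqref{eq:count}, the first factorization gives $M_{\mu_Y}(V)=0$, whereas the
second gives $M_{\mu_Y}(V)=1$. This is a contradiction.

\bigskip

\underline{Step 2.}
Assume that $V=Z^m=Z^{m-1}Y$ is as in Step 1. Fix a representative of $V$, with
function field $K$, and identify $K$ with the function fields of both products.
Let $\Val$ be the space of nontrivial real valuations of $K$ that are trivial on
$\CC$, with the topology of pointwise convergence on $K^\times$. Define
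$$
\Sigma:=\bigl\{c\,\ord_E\ :\ c\in\QQ_{>0},\ E\text{ polar},\
\overline\mu_Z([E])=m-1\bigr\}\subseteq\Val .
$$
This set does not depend on a factorization. We describe it in two ways.

Choose a product of snc models for either factorization into indecomposables. By
Lemma \ref{lem:polar}, a polar divisor $E$ is monomial at a product of polar
strata $W_i$, and $[E]=\prod_i[W_i]\cdot\T^j$ for some $j$. Hence
$\overline\mu_Z([E])$ counts the factors equal to $Z$ for which $W_i$ is the whole
model. We obtain the following two descriptions of $\Sigma$.
\begin{enumerate}
\item[(a)] For the product $Z^m$, we have $\Sigma=\Sigma_1\sqcup\dots\sqcup\Sigma_m$.
Here $\Sigma_i$ is the nonempty set of monomial valuations with positive rational
weights at polar strata that are proper in the $i$-th factor only.
\item[(b)] For the product $Z^{m-1}Y$, the set $\Sigma$ consists of the monomial
valuations with positive rational weights at the proper polar strata pulled back
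from the model of $Y$.
\end{enumerate}

First assume that $Y=\T$. Then $d=1$, so $Z$ is represented by a logarithmic form
on $\PP^1$. Such a form has at least two poles. By (a), the set $\Sigma$ has at
least $2m\geq4$ rays. By (b), it has exactly two. This is a contradiction.

Now assume that $Y=Y_1Y_2$, where both factors have positive dimension. We show
that the closure $\overline\Sigma$ of $\Sigma$ in $\Val$ is both disconnected and
connected.

In description (a), let $K_i\subset K$ be the function field of the $i$-th factor,
and let $K^{(i)}\subset K$ be that of the product of the other factors. By the
definition of monomial valuations, every $v\in\Sigma_i$ satisfies
\begin{equation}\label{eq:gauss}
v\Bigl(\sum_k f_kg_k\Bigr)=\min_k v(f_k)
\end{equation}
whenever the $f_k$ belong to $K_i^\times$ and the $g_k\in K^{(i)}$ are linearly
independent over $\CC$. This is a closed condition, so it holds on
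$\overline{\Sigma_i}$. In particular, the elements of $\overline{\Sigma_i}$ are
trivial on $K^{(i)}$. Suppose that
$v\in\overline{\Sigma_i}\cap\overline{\Sigma_j}$ with $i\neq j$. Then $v$ is trivial
on $K_i\subseteq K^{(j)}$, and \eqref{eq:gauss} shows that it is trivial on $K$.
This is excluded by the definition of $\Val$. Thus $\overline\Sigma$ is a disjoint
union of $m\geq2$ nonempty closed sets.

In description (b), let $\Sigma_\RR\subseteq\Val$ be the set obtained by allowing
real weights. The set $\Sigma$ is dense in $\Sigma_\RR$. Moreover, $\Sigma_\RR$ is
the union of the continuous images of the convex sets
$$
\bigl(\RR_{\geq0}^{r_1}\times\RR_{\geq0}^{r_2}\bigr)\setminus\{0\},
$$
one for each pair of polar strata of the models of $Y_1$ and $Y_2$, with
codimensions $(r_1,r_2)\neq(0,0)$. Each of these connected pieces contains the
valuation of a polar boundary component of one of the two models. Both models
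have such a component, because $Y_1$ and $Y_2$ are rationally connected of
positive dimension. If $D_1$ and $D_2$ are polar boundary components of the first
and second model respectively, their valuations lie in the piece attached to
$D_1\times D_2$. It follows that $\Sigma_\RR$ is connected, and so is its closure
$\overline\Sigma$. This contradiction proves that $m=m'$.

\bigskip

\underline{Step 3.}
We now have $m=m'\geq1$. Define an additive function $w_0$ on $\Lrc_{<n}$ by its
values on indecomposables:
$$
w_0(Z)=w_0(\T)=0,\qquad w_0(X)=n\dim X\quad\text{for }X\neq Z,\T .
$$
Fix an indecomposable $Q\in\Lrc_{<n}$ different from $Z$ and $\T$, and let $w$ be
either $w_0$ or $w_0+\mu_Q$. By Lemma \ref{lem:extend}, we have
$\overline w(F)\leq(n+1)\dim F$ for all $F\in\Li_{<n}$.

Let $X$ be an indecomposable factor of $P$ or $P'$, of dimension $e$. Every proper
face $F$ of $X$ satisfies
$$
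\overline w(F)\leq(n+1)(e-1)\leq ne\leq w(X).
$$
Thus the maximum of $\overline w$ on the faces of $X$ is $w(X)$. On the faces of
$\T$, the function $\overline w$ vanishes. Finally, since $w(Z)=0$ and
$\overline w\geq0$, the maximum $\delta$ of $\overline w$ on the faces of $Z$ is
attained at a proper face. As $Z$ occurs in both factorizations, Lemma
\ref{lem:max} gives
$$
m\delta+w(P)=M_w(V)=m\delta+w(P').
$$
Hence $w(P)=w(P')$ for both choices of $w$. Subtracting, we find
$\mu_Q(P)=\mu_Q(P')$. Since $Q$ was arbitrary, $P$ and $P'$ have the same factors.
Comparing dimensions in \eqref{eq:two}, we conclude that $a=a'$.
\end{proof}

\subsection{Some examples}

The following examples show that cancellation fails if we allow double poles,
pluricanonical forms, or varieties that are not rationally connected.

\begin{example}[Double poles]
The form $dt$ on $\AAA^1$ has a double pole at infinity. Let $X$ be the irrational
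threefold of \cite{BCSS}, with any nonzero rational $3$-form $\omega$, and give
affine spaces their translation invariant forms. Since $X\times\AAA^3$ is
rational, its product form can be written as $f\,dz_1\wedge\dots\wedge dz_6$ in
suitable birational coordinates. After multiplying by $(\AAA^1,dt)$ and setting
$z_7:=ft$, we obtain $dz_1\wedge\dots\wedge dz_7$. Thus there is a volume
preserving birational map from $X\times\AAA^4$ to $\AAA^3\times\AAA^4$, although
$X$ is not birational to $\AAA^3$.
\end{example}

\begin{example}[Index two]\label{ex:index}
Let $\Delta:=\frac12[0]+\frac12[\infty]+[1]$. The log Calabi--Yau pair
$(\PP^1,\Delta)$ has index two, and corresponds to the quadratic differential
$(dx)^2/\bigl(x(1-x)^2\bigr)$. Consider the birational change of variables
$$
s:=\frac yx,\qquad u:=\frac{1-y}{1-x}.
$$
We have $dx\wedge dy=x\,dx\wedge ds$. Modulo $ds$, we also have
$du/u=(1-s)\,dx/\bigl((1-x)(1-y)\bigr)$. Therefore
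$$
\frac{(dx\wedge dy)^2}{x(1-x)^2\,y(1-y)^2}
=\frac{(ds\wedge du)^2}{s(1-s)^2\,u^2}.
$$
Thus $(\PP^1,\Delta)\times(\PP^1,\Delta)$ is crepant birational to
$(\PP^1,\Delta)\times(\PP^1,[0]+[\infty])$. However, $(\PP^1,\Delta)$ is not
crepant birational to $(\PP^1,[0]+[\infty])$. This is an identity of the form
$Z^2=Z\T$, which Step 2 excludes in index one.
\end{example}

\begin{example}[Elliptic curves and plane cubics]\label{ex:cubics}
Shioda \cite{Shi} found complex elliptic curves $E,E',E''$ with
$E\times E'\simeq E\times E''$ and $E'\not\simeq E''$. Equipped with their regular
$1$-forms, they show that cancellation fails in $\Li$.

Embed the three curves as plane cubics. The pair $(\PP^2,E')$ has $E'$ as its
only polar divisor, so it is not crepant birational to $(\PP^2,E'')$. By Theorem
\ref{thm:pairs}, the fourfold pairs
$$
(\PP^2,E)\times(\PP^2,E')\qquad\text{and}\qquad(\PP^2,E)\times(\PP^2,E'')
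$$
are not crepant birational either. Yet they have the same underlying variety, the
same dual complex, and isomorphic minimal log canonical centers.
\end{example}

\section{Log Calabi--Yau pairs}\label{sec:pairs}

Let $(X,B)$ be a log Calabi--Yau pair of index one, and let $\omega$ be a rational
form of top degree with divisor $-B$. The log discrepancy of a divisor $E$ over
$X$ is $1+\ord_E(\omega)$. Since the pair is log canonical, $\omega$ is a
logarithmic volume form. It is unique up to a scalar, so the pair defines a class
$[X,B]\in\Li$.

A birational map between two such pairs is crepant if and only if the two forms
have the same divisor on a common projective resolution. This happens exactly
when their ratio is constant. Hence two pairs are crepant birational if and only
if they have the same class. The class of a product of pairs is the product of
their classes.

\begin{proof}[Proof of Theorem \ref{thm:pairs}]
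The first statement is the cancellation property of Theorem \ref{thm:main}. For
the second, unique factorization shows that a product of two elements of $\Lrc$ is
a power of $\T$ if and only if both are powers of $\T$.
\end{proof}

Theorem \ref{thm:main} also has a consequence for isomorphisms of open varieties.
For a smooth variety $U$ with an snc compactification $(X,D)$, the space
$$
\Omega(U):=H^0\bigl(X,\Omega_X^{\dim U}(\log D)\bigr)
$$
depends only on $U$. Its dimension is the logarithmic geometric genus
$\overline p_g(U)$.

\begin{coro}
Let $U$, $U'$ and $Y$ be smooth quasi-projective varieties with rationally
connected compactifications. Assume that $\overline p_g(U)\geq1$ and
$\overline p_g(Y)=1$. If $U\times Y\simeq U'\times Y$, then $U$ and $U'$ are
birational.
\end{coro}

\begin{proof}
Choose nonzero forms $\omega\in\Omega(U)$ and $\eta\in\Omega(Y)$. The K\"unneth
formula gives $\Omega(U'\times Y)=\Omega(U')\wedge\eta$. Hence the isomorphism
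carries $\omega\wedge\eta$ to $\omega'\wedge\eta$ for some nonzero
$\omega'\in\Omega(U')$. Cancelling $[Y,\eta]$, we get $[U,\omega]=[U',\omega']$.
\end{proof}

\section{Tori of volume preserving birational maps}\label{sec:tori}

An \textit{algebraic torus} of dimension $r$ in $\Bir(X,\omega)$ is the image of a
faithful rational action of $\GG_m^r$ on $X$ that preserves the line $\CC\omega$.
We use a classical consequence of Rosenlicht's results on quotients and cross
sections \cite{Ros}; see also \cite{Pop}. A variety with a faithful rational action
of $\GG_m^r$ is equivariantly birational to a product $Y\times\GG_m^r$, on which the
torus acts by translation in the second factor.

\begin{lemma}\label{lem:split}
If the action preserves $\CC\omega$ and $\omega$ is logarithmic, then there is a
logarithmic volume form $\eta$ on $Y$ such that
$$
\omega=\eta\wedge\frac{du_1}{u_1}\wedge\dots\wedge\frac{du_r}{u_r}.
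$$
\end{lemma}

\begin{proof}
The torus acts on $\CC\omega$ by a character $u^\chi$, with $\chi\in\ZZ^r$. Hence
$u^{-\chi}\omega$ is invariant, and has the displayed form for some rational form
$\eta$ on $Y$. The orders of $\omega$ along $u_i=0$ and $u_i=\infty$ are
$\chi_i-1$ and $-\chi_i-1$. Both are at least $-1$, so $\chi=0$. Finally, $\eta$ is
an iterated residue of $\omega$ up to sign, so it is logarithmic by Lemma
\ref{lem:polar}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conj}]
By Lemma \ref{lem:split}, two tori of dimension $r$ give decompositions
$$
[X,\omega]=[Y,\eta]\,\T^r=[Y',\eta']\,\T^r .
$$
By Theorem \ref{thm:torus}, there is a birational map $\varphi:Y\dashrightarrow Y'$
such that $\varphi^*\eta'$ is a scalar multiple of $\eta$. The composite
$$
X\dashrightarrow Y\times\GG_m^r
\overset{\varphi\times\mathrm{id}}{\dashrightarrow}
Y'\times\GG_m^r\dashrightarrow X
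$$
belongs to $\Bir(X,\omega)$ and conjugates the first torus to the second.

Now write $[X,\omega]=A_0\T^a$ as in Theorem \ref{thm:torus}. The uniqueness of
this expression gives $r\leq a$ and $[Y,\eta]=A_0\T^{a-r}$. Thus a torus of
dimension $a-r$ acts faithfully and rationally on $Y$, preserving $\eta$. Its
product with $\GG_m^r$ is a torus of dimension $a$ in $\Bir(X,\omega)$ that
contains the given one. Hence every maximal torus has dimension $a$.
\end{proof}

\end{document}
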